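\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bu}{\bar u}
\newcommand{\bD}{\mathbf D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sfr}{\mathsf r}
\newcommand{\sfe}{\mathsf e}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Global solutions for 1D cubic dispersive equations]{Global solutions for 1D cubic dispersive equations: quasilinear flows of arbitrary order and the focusing case}
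\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ifrim and Tataru conjectured that one dimensional dispersive flows with a cubic defocusing nonlinearity have global decaying solutions for all small data, localized or not, and that conservative flows of either sign have solutions up to time $\epsilon^{-8}$. This was known for semilinear flows and for quasilinear Schr\"odinger flows. We prove both conjectures, at high regularity, for quasilinear flows of arbitrary order. The dispersion relation is any strictly convex symbol, and the nonlinearity is polynomial, phase invariant and possibly nonlocal.

We then go past the time $\epsilon^{-8}$ in the focusing case. We find a balance law for the Sobolev norms, governed by a single explicit coefficient $\kappa(\xi)$. If $\kappa$ is negative wherever the flow is not defocusing, then all small solutions are global forward in time and disperse. For a model with $\kappa>0$ we construct solutions which grow by a power of $\epsilon^{-1}$ in time $\epsilon^{-8}$. Thus the second conjecture is sharp.
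\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article concerns the long-time behavior of small solutions to dispersive equations on the line, for data which are only assumed to lie in a Sobolev space. A cubic nonlinearity is not perturbative in this setting, and no pointwise decay rate is available. Ifrim and Tataru \cite{IT1,IT2} proposed that the outcome is nevertheless universal.

\begin{conjecture}\label{c:global}
If a one dimensional dispersive flow has a cubic defocusing nonlinearity, then its small solutions are global and disperse.
\end{conjecture}

\begin{conjecture}\label{c:long}
If the cubic nonlinearity is only conservative, then data of size $\epsilon$ yield solutions up to a time of order $\epsilon^{-8}$.
\end{conjecture}

Dispersion is understood here through global $L^6_{t,x}$ and bilinear $L^2_{t,x}$ bounds. The conjectures were first proved for semilinear Schr\"odinger flows with phase rotation symmetry \cite{IT1,IT2}. General dispersion relations were treated in \cite{IT4}, and negative Sobolev spaces in \cite{IMT}, both for semilinear equations. The quasilinear Schr\"odinger flow was settled in \cite{IT3}. For real quasilinear Klein--Gordon equations, which lie outside the class studied here, \cite{HIT} gives the lifespan $\epsilon^{-4}$.

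These works leave two questions open. The first is whether the conjectures hold for quasilinear flows with other dispersion relations. The proof in \cite{IT3} is built around a second order operator and its metric, and for most other flows even a local theory is missing. The second is what happens to a focusing flow after the time $\epsilon^{-8}$. This time is expected to be optimal for generic equations \cite{IT2,IT3}, because of the slow evolution of small solitons. We address both questions.

\subsection{The equations}
We consider
\begin{equation}\label{eq}
iu_t=a(D)u+N(u),\qquad u(0)=u_0,\qquad u:\R\times\R\to\mathbb C .
\end{equation}
The nonlinearity is a finite sum of forms of odd degrees $d\geq3$,
\[
N_d(u)(x)=(2\pi)^{-\frac d2}\int e^{ix(\xi_1-\xi_2+\dots+\xi_d)}c_d(\xi)\,\hat u(\xi_1)\overline{\hat u(\xi_2)}\cdots\hat u(\xi_d)\,d\xi .
\]
The Fourier transform is unitary, so $|u|^2u$ has symbol $1$. The symbols $c_d$ are smooth, and are taken symmetric in the odd variables and in the even variables. Let $\xi_{(1)}\geq\xi_{(2)}\geq\cdots$ be the numbers $\la\xi_b\ra$ in decreasing order. We say that such a form has \emph{order} $\mu$ if for each multiindex $\ell$ there is an exponent $C_\ell$ with
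\[
|\partial^\ell c_d|\lesssim \xi_{(1)}^{\mu}\,\xi_{(2)}^{C_\ell}.
\]
It is \emph{regular} if all the symbols $\la\xi_b\ra\partial_{\xi_b}c_d$ also have order $\mu$. We make two assumptions throughout, for some $m\geq1$ and $C_0\ge0$.

\begin{enumerate}[label=(H\arabic*)]
\item The symbol $a$ is smooth and real, and
\[
|a^{(\ell)}(\xi)|\lesssim_\ell\la\xi\ra^{m-\ell},\qquad a''(\xi)\gtrsim\la\xi\ra^{-C_0},\qquad |a'(\xi)-a'(0)|\gtrsim|\xi|^{m-1}\ \text{ for }|\xi|\geq1 .
\]
\item $N=N_H+R$, where $R$ has order $m-1$, and $N_H$ is regular of order $m$ and equals $\partial H/\partial\bu$ for some real functional $H$.
\end{enumerate}

Thus the nonlinearity may have the same order as the dispersion. Condition (H2) asks only that its principal part be symmetric. The term $R$ is arbitrary, so in general there is no conservation law, and the usual energy estimate loses derivatives if $m>1$.

\begin{definition}
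Let $\gamma(\xi)=c_3(\xi,\xi,\xi)$. The flow \eqref{eq} is \emph{conservative} if $\gamma$ is real. It is \emph{defocusing} if moreover $\gamma(\xi)\gtrsim\la\xi\ra^{-C_0}$.
\end{definition}

In \cite{IT3} the gradient of $c_3$ is also required to be real on the diagonal. The weaker notion used here appears in \cite{IMT}.

The class includes the quasilinear Schr\"odinger flows $iu_t+g(|u|^2)u_{xx}=\mathcal N(u,u_x)$ with $g$ a real polynomial, $g(0)=1$, and $\mathcal N$ a phase invariant polynomial at most quadratic in $u_x,\bu_x$. It includes higher order flows, such as the defocusing equation
\[
iu_t=(1+|u|^2)u_{xxxx}-u_{xx}+|u|^2u .
\]
It also includes the following inhomogeneous versions of the model of Majda, McLaughlin and Tabak \cite{MaMcT}:
\[
iu_t=\la D\ra^mu+\la D\ra^\mu\big(|\la D\ra^\mu u|^2\la D\ra^\mu u\big),\qquad m\geq1,\quad 0\le\mu\le m/2 .
\]
These are defocusing, and they are energy supercritical if $\mu>m/2-1/4$.

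\subsection{Long-time and global solutions}
In Theorems~\ref{t:long}--\ref{t:foc} we take $s\geq s_0$, with $s_0$ depending only on the equation, and we assume that
\[
\|u_0\|_{H^s}\le\epsilon\ll_s1 .
\]
Uniqueness holds in $L^\infty_{loc}H^s$. We write $u^y(x)=u(x-y)$.

\begin{theorem}\label{t:long}
Let \eqref{eq} be conservative. Then there is a unique solution for $|t|\le c\epsilon^{-8}$. It satisfies $\|u(t)\|_{H^s}\le2\epsilon$ and
\begin{equation}\label{long}
\big|\,\|u(t)\|_{H^s}^2-\|u_0\|_{H^s}^2\big|\lesssim\epsilon^4+|t|\epsilon^{10}.
\end{equation}
\end{theorem}

\begin{theorem}\label{t:global}
Let \eqref{eq} be defocusing. Then the solution is global, and
\[
\|u\|_{L^\infty_tH^s_x}\le2\epsilon,\qquad \|\la D\ra^{\frac s4}u\|_{L^6_{t,x}}\lesssim\epsilon^{\frac23},\qquad \sup_y\|\partial_x(u\bu^y)\|_{L^2_{t,x}}\lesssim\epsilon^2 .
\]
Further, $\|u(t)\|_{L^\infty}\to0$ as $t\to\pm\infty$.
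\end{theorem}

\subsection{The focusing case}
For a conservative flow, define $\alpha$ by the expansion
\[
\Im\big[c_3(\xi,\xi,\eta)+c_3(\eta,\eta,\xi)\big]=\alpha\big(\tfrac{\xi+\eta}2\big)(\xi-\eta)^2+O(|\xi-\eta|^4),
\]
and set
\begin{equation}\label{kappa}
\kappa(\xi)=2\Im c_5(\xi,\dots,\xi)-\frac{2\alpha(\xi)\gamma(\xi)}{a''(\xi)},\qquad
\vartheta(\xi)=\frac{\gamma(\xi)}{a''(\xi)}\Im\partial_2c_3(\xi,\xi,\xi).
\end{equation}
Formally, $\kappa$ measures the rate at which a small soliton of frequency $\xi$ gains mass, and $\vartheta$ measures the drift of its frequency. Flows which are conservative in the sense of \cite{IT3} have $\vartheta=0$.

\begin{theorem}\label{t:foc}
Let \eqref{eq} be conservative, with $\vartheta=0$ and
\begin{equation}\label{stable}
\max\{\gamma(\xi),-\kappa(\xi)\}\gtrsim\la\xi\ra^{-C_0}.
\end{equation}
Then the solution exists for all $t\geq0$, and on $[0,\infty)\times\R$ it satisfies
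\[
\|u\|_{L^\infty_tH^s_x}\le2\epsilon,\qquad \|\la D\ra^{\frac s4}u\|_{L^6_{t,x}}\lesssim\epsilon^{\frac13},\qquad \sup_y\|\partial_x(u\bu^y)\|_{L^2_{t,x}}\lesssim\epsilon .
\]
Further, $\|u(t)\|_{L^\infty}\to0$ as $t\to+\infty$.
\end{theorem}

The flow may be focusing at every frequency, $\gamma$ may change sign, and no monotone quantity is assumed. For instance,
\[
iu_t+\tfrac12u_{xx}+|u|^2u=ib_1u\,D^2\la D\ra^{-2}|u|^2+ib_2|u|^4u,\qquad b_1,b_2\in\R,
\]
has $\gamma=-1$ and $\kappa=2(b_1+b_2)$. All its small solutions disperse as soon as $b_1+b_2<0$, even if one of the two terms on the right creates mass. For $b_1=b_2=0$ there are small solitons, so \eqref{stable} cannot be dropped. For $\kappa>0$ the uniform bound itself can fail.

\begin{theorem}\label{t:sharp}
There is $c>0$ such that for all small $\epsilon$ the solution to
\begin{equation}\label{model}
iu_t+\tfrac12u_{xx}+|u|^2u=i|u|^4u,\qquad u(0)=\epsilon^2\operatorname{sech}(\epsilon^2x),
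\end{equation}
satisfies $\|u(t)\|_{L^2}\geq\epsilon^{1-c}$ at some time $t\approx\epsilon^{-8}$.
\end{theorem}

These data have size $\approx\epsilon$ in every $H^s$. Hence the time scale for the uniform bound in Theorem~\ref{t:long}, and in the long-time theorem of \cite{IT3}, cannot be improved. We expect the same growth whenever $\vartheta=0$ and $\gamma<0<\kappa$ at some frequency, but we prove it only for \eqref{model}. We also stress that our theorems require high regularity and a polynomial nonlinearity. They do not contain the low regularity results of \cite{IT3,IT4,IMT}.

\subsection{Outline of the paper}
The framework is that of Ifrim and Tataru. From \cite{IT1,IT2,IT3,IT4} we take the density-flux identities with quartic corrections, the division argument near the diagonal, the bilinear bounds with translations, and the interpolation which produces the time $\epsilon^{-8}$. Interaction Morawetz identities originate in \cite{CKSTT}, and in one dimension in \cite{CGT,PV}. Section~\ref{s:not} sets up the norms and the multilinear estimates. The rest is organized as follows.

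\medskip
\emph{Density-flux relations at top order.} In Section~\ref{s:df} we construct local conservation laws for all frequency weights of order $2s$. Their sources lose exactly the $m-1$ derivatives which transversality recovers. The construction splits the weight into an odd part and an even multiple of $a$, and uses no paradifferential reduction.

\medskip
\emph{The interaction Morawetz identity as an equation.} In Section~\ref{s:mor} we choose the interaction functional so that its derivative is a \emph{prescribed} quartic form. This converts every resonant quartic source into a sextic one, whatever the sign of $\gamma$. Doing this locally in space lets us control the interactions of high and low frequencies in the focusing case as well.

\medskip
\emph{The balance law.} In Section~\ref{s:bal} we obtain, up to small errors,
\[
\int F(\xi)|\hat u(t,\xi)|^2d\xi\ \Big|_{t_0}^{t_1}=\cL(\kappa F+\vartheta F').
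\]
Here $\cL$ describes how $\iint|u|^6$ is distributed in frequency. Up to the same errors it is a positive functional, and it vanishes where $\gamma>0$. The a priori bounds in Theorems~\ref{t:long}--\ref{t:foc} all follow from these facts.

\medskip
\emph{Existence, uniqueness and sharpness.} Section~\ref{s:wp} completes the proofs of the first three theorems. Uniqueness uses a weight of Doi's type \cite{Doi}, as in the local theory of quasilinear Schr\"odinger equations \cite{KPV}. Section~\ref{s:sharp} proves Theorem~\ref{t:sharp}, by justifying the prediction of formal soliton perturbation theory \cite{KN} for this model.

\section{Notations and preliminaries}\label{s:not}

\subsection{Conventions}
Passing to a moving frame and rotating the phase, we assume that $a(0)=1$ and $a'(0)=0$. Then $a\approx\la\xi\ra^m$, and (H1) gives
\begin{equation}\label{transv}
|a'(\xi)-a'(\eta)|\gtrsim\la\xi\ra^{m-1}\la\eta\ra^{-C}\qquad\text{if }|\xi-\eta|\geq1 .
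\end{equation}
Indeed, the left side is always $\gtrsim\la\eta\ra^{-C_0}$ by convexity, and it is $\gtrsim\la\xi\ra^{m-1}$ when $\la\xi\ra^{m-1}\gg\la\eta\ra^{m-1}$.

In exponents, $C$ and $M$ denote numbers which depend only on the equation, and \emph{not on $s$}. We fix $\nu$ much larger than all of them, and take
\[
s\geq10\nu,\qquad \sigma=s+\tfrac{m-1}2 .
\]
Implicit constants may depend on $s$. We write $q\prec W$ if $|\partial^\ell q|\lesssim W$ for all $\ell$ up to a sufficiently high order, which depends only on the equation. We use the real inner product $\la f,g\ra=\Re\int f\bar g$.

Let $\sum_{j\in\mathbb Z}\phi_j=1$, where $\phi_j=\phi(\cdot-j)$ is smooth, real and supported in $[j-1,j+1]$. Set $u_j=\phi_j(D)u$ and $\varrho(x)=\la x\ra^{-4}$. We use two standard facts. First, if $q\prec W$, with $W$ essentially constant on unit cubes, then the form with symbol $q$ evaluated at $(u_{j_1},\bu_{j_2},\dots)$ is a superposition of products $u_{j_1}^{y_1}\bu_{j_2}^{y_2}\cdots$, with kernel $O(W(j)\la y\ra^{-M})$. Second, if $m_k\prec1$ is supported within $O(1)$ of $k$, then
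\begin{equation}\label{square}
\sum_k|m_k(D)f|^2\lesssim\varrho*|f|^2 .
\end{equation}
This follows from Plancherel's theorem after splitting $f$ into unit spatial intervals.

\subsection{Densities and resonances}
For an even $d$ we write
\[
\Sigma=\xi_1-\xi_2+\dots-\xi_d,\qquad\Omega=a(\xi_1)-a(\xi_2)+\dots-a(\xi_d).
\]
A \emph{density} is a form in $(u,\bu,\dots,u,\bu)$ whose symbol $q$ is supported in $|\Sigma|\lesssim1$. There $\xi_{(1)}\approx\xi_{(2)}$. The operator $\partial_x$ multiplies $q$ by $i\Sigma$, and the time derivative along the linear flow multiplies it by $-i\Omega$. We set $q^\Delta(\xi)=q(\xi,\dots,\xi)$.

A density has \emph{order} $\mu$ if $q\prec\xi_{(1)}^\mu\xi_{(3)}^C$, where the last factor is omitted for $d=2$. A density of order $2s$ is $O(\|u\|_{H^s}^d)$ in $L^1_x$. To see this, put the two highest frequencies in $L^2$ and the others in $L^\infty$.

A density is \emph{balanced} if $q$ is supported within $O(1)$ of the diagonal $\xi_1=\dots=\xi_d$. It is \emph{balanced at $k$} if $q$ is supported within $O(1)$ of $(k,\dots,k)$. It is \emph{transversal} if $q$ vanishes within a sufficiently large fixed distance of the diagonal. Using symmetric cutoffs, we split any density into a transversal one and a sum over $k$ of densities balanced at $k$.

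For $d=4$ and $\Sigma=0$ we set
\[
A=\xi_1-\xi_2=\xi_4-\xi_3,\qquad B=\xi_2-\xi_3=\xi_1-\xi_4 .
\]
With $a'_{12}=(a(\xi_1)-a(\xi_2))/(\xi_1-\xi_2)$, and $a'_{34}$ defined in the same way, we have
\begin{equation}\label{factor}
a'_{12}-a'_{34}=Bg,\qquad\Omega=ABg,\qquad g=\int_0^1\!\!\int_0^1a''(\xi_3+\theta A+\tau B)\,d\theta d\tau .
\end{equation}
Near the diagonal $g^{-1}\prec\xi_{(1)}^C$, and $g^\Delta=a''$.

Two types of balanced densities will be important:
\begin{itemize}
\item $Q_4[n]$ has symbol $n(\xi)(\xi_1-\xi_4)(\xi_2-\xi_3)$. The model is $|\partial_x|u|^2|^2$.
\item $Q_6[h]$ has symbol $h(\xi_1)\zeta(\xi_2-\xi_1,\dots,\xi_6-\xi_1)$, where $\zeta$ is a fixed smooth cutoff with $\zeta(0)=1$. The model is $|u|^6$.
\end{itemize}

\subsection{The control parameters}
Until the end of Section~\ref{s:bal} the flow is conservative, and $u$ is a solution on a compact interval $I$ with
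\[
\|u\|_{L^\infty(I;H^s)}\le\delta\ll1 .
\]
Space-time norms and integrals are taken over $I\times\R$. We set $\cL(h)=\iint Q_6[h]\,dxdt$.

Call a function $h(\xi)$ \emph{admissible} if $h\gtrsim\la\xi\ra^{2s-C}$ and $h\prec\la\xi\ra^{2s+C}$. Fix unit scale bumps $\psi_k\geq0$ with $\sum\psi_k^6=1$, and for admissible $h$ define
\[
\cP(h)=\sum_k\|(\psi_kh^{\frac16})(D)u\|_{L^6}^6 .
\]
The function
\[
h_0=\la\xi\ra^{2s}\big(\kappa^2+\vartheta^2+\la\xi\ra^{-2C_0}\big)^{\frac12}
\]
is admissible. Our control parameters are
\begin{align*}
X_{tr}^2&=\sup_{j,y}\sum_{|k-j|\geq10}\la k\ra^{2\sigma}\la j\ra^{2\nu}\|u_k\bu_j^y\|_{L^2}^2,\\
X_{bal}^2&=\sup_{|k-j|<10}\ \sup_y\ \la k\ra^{2s-\nu}\big(\|u_k\|_{L^6}^6+\|\partial_x(u_k\bu_j^y)\|_{L^2}^2\big),\\
\bD&=\cP(h_0),\qquad\qquad X^2=X_{tr}^2+X_{bal}^2+\bD .
\end{align*}
Since $\|u_k\|_{L^\infty}\lesssim\delta\la k\ra^{-s}$, both $X_{bal}$ and $\bD$ are finite. We \emph{assume} that $X_{tr}<\infty$. Multiplier bounds on the unit scale give
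\begin{equation}\label{D}
\|u_k\|_{L^6}^6\lesssim\la k\ra^{-2s+C}\bD,\qquad\bD\lesssim\sum_k\la k\ra^{2s+C}\|u_k\|_{L^6}^6 .
\end{equation}

\subsection{Multilinear estimates}
The next two lemmas hold uniformly when each argument $u$ is replaced by an arbitrary translate.

\begin{lemma}\label{l:tr}
Let $Q$ be a transversal density of degree $d\geq4$. Suppose that its symbol is $\prec\xi_{(1)}^{2\sigma}\xi_{(3)}^{\nu/2}$ if $d=4$, and $\prec\xi_{(1)}^{2\sigma}\xi_{(3)}^{s/2}$ if $d\geq6$. Then
\[
\|Q\|_{L^1}\lesssim\delta^{d-4}X_{tr}^2 .
\]
\end{lemma}

\begin{proof}
Decompose all arguments into unit pieces. The kernels have a common integrable majorant, so we may fix the translations and estimate products. Relabel the pieces so that $|j_1|\geq\dots\geq|j_d|$. We put two pairs of factors in $L^2$ and the remaining factors in $L^\infty$.

If $|j_{d-1}|\le|j_2|-10$, we use the pairs $(j_1,j_{d-1})$ and $(j_2,j_d)$. For fixed $j_3,\dots,j_d$, the index $j_1$ determines $j_2$ up to $O(1)$, and conversely. So we may sum over $j_1,j_2$ by Cauchy--Schwarz. The remaining sum converges, because the weight $\la j_3\ra^{\nu/2}$, or $\la j_3\ra^{s/2}$, is multiplied by
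\[
\la j_{d-1}\ra^{-\nu}\la j_d\ra^{-\nu}\prod_{3\le b\le d-2}\la j_b\ra^{-s}.
\]

Otherwise all indices except possibly $j_d$ have size $\lambda\approx\la j_1\ra$. List them in increasing order as $l_1\le\dots\le l_d$. If $d-1$ of them were within $10$ of each other, then the condition $|\Sigma|\lesssim1$ would place the last one within $O(1)$ of them, contrary to transversality. Hence $l_{d-1}-l_1\geq10$ and $l_d-l_2\geq10$. These two pairs contribute $\lambda^{-2\sigma-\nu}X_{tr}^2$. If $d\geq6$, one of the remaining factors contributes $\delta\lambda^{-s}$. There are $O(\lambda^d)$ tuples for each dyadic $\lambda$, so the sum converges.
\end{proof}

\begin{lemma}\label{l:bal}
Consider densities balanced at $k$.
\begin{enumerate}[label=(\alph*)]
\item If $n\prec1$, then $\|Q_4[n]\|_{L^1}\lesssim\la k\ra^{-2s+\nu}X^2$. The same bound holds for any sextic density with symbol $\prec1$.
\item If $Q$ has symbol $q\prec1$, and either $d\geq8$, or $d=6$ and $q^\Delta=0$, then
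\[
\|Q\|_{L^1}\lesssim\delta\la k\ra^{-3s+\nu}X^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $l,l'=k+O(1)$, the norms $\|\partial_x(u_l\bu_{l'}^y)\|_{L^2}$ and $\|u_l\|_{L^6}^3$ are $O(\la k\ra^{-s+\nu/2}X)$. H\"older's inequality gives (a), and also (b) for $d\geq8$.

If $d=6$ and $q^\Delta=0$, then $q=\sum_{b=1}^5(\xi_b-\xi_{b+1})q_b$, with $q_b\prec1$ balanced at $k$. Each term contains an expression $\partial_x(u_l\bu_{l'}^y)$, which we put in $L^2$. Three other factors go in $L^6$, and the last one in $L^\infty$.
\end{proof}

So a balanced sextic density is determined by its diagonal values, up to small errors. This gives positivity.

\begin{lemma}\label{l:pos}
a) If $h$ is admissible, then $\cL(h)=\cP(h)+O(\delta X^2)$.

b) If $h\prec\la\xi\ra^{2s+C}$ and $|h|\lesssim h_0$, then $\|Q_6[h]\|_{L^1}\lesssim X^2$.
\end{lemma}

\begin{proof}
For admissible $h$, the densities $Q_6[h]$ and $\sum_k|(\psi_kh^{1/6})(D)u|^6$ agree on the diagonal. By Lemma~\ref{l:bal}(b), their difference has $L^1$ norm
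\[
\lesssim\sum_k\la k\ra^{2s+C}\,\delta\la k\ra^{-3s+\nu}X^2\lesssim\delta X^2 .
\]
This proves (a), and shows that $\|Q_6[h]\|_{L^1}\le\cP(h)+O(\delta X^2)$.

In (b) we may assume that $h$ is real and $|h|\le h_0$. Then $2h_0\pm h$ are admissible, and (a) gives $\cP(2h_0+h)+\cP(2h_0-h)=4\bD+O(\delta X^2)$. Now write $h=(2h_0+h)-2h_0$.
\end{proof}

\section{Density-flux relations}\label{s:df}

A \emph{weight} is a function $F(\xi)$ with
\[
F\prec\la\xi\ra^{2s},\qquad F'\prec\la\xi\ra^{2s-1}.
\]
These bounds are uniformly preserved under multiplication by a smooth cutoff at a large frequency scale. All computations below are first made with such truncated weights, for which they are justified when $u\in L^\infty H^s$, and the truncation is removed at the end. We do not display this step.

Let $\chi\in C_c^\infty(\R)$ be any fixed real even function which equals $1$ near $0$. The part of degree $d$ of a sum of densities $e$, and also its symbol, is denoted by $e^{(d)}$.

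\begin{proposition}\label{p:df}
For each weight $F$ there are finite sums of densities $e_F$ and $p_F$, of orders $2s$ and $2\sigma$ respectively, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $e_F^{(2)}=F(\xi_1)\chi(\xi_1-\xi_2)$ and $p_F^{(2)}=a'_{12}\,e_F^{(2)}$.
\item For some function $\beta$ independent of $F$,
\[
(p_F^{(4)})^\Delta-a'\,(e_F^{(4)})^\Delta=\tfrac12\gamma F'+\beta F .
\]
\item The source $\cS_F=\partial_te_F+\partial_xp_F$ has the form
\[
\cS_F=Q_4[n_F]+Q_6[2F\Im c_5^\Delta]+\cE,\qquad\|\cE\|_{L^1}\lesssim X_{tr}^2+\delta X^2,
\]
where $n_F\prec\xi_{(1)}^{2s+C}$ is balanced, and
\begin{equation}\label{nF}
n_F^\Delta=2\alpha F-F'\Im(\partial_2c_3)^\Delta .
\end{equation}
\end{enumerate}
If instead $F\prec1$ is supported within $O(1)$ of $k$, then we can take $e_F,p_F$ balanced at $k$, with symbols $\prec\la k\ra^C$, so that (i) and (ii) hold and
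\begin{equation}\label{loc-source}
\|\cS_F\|_{L^1}\lesssim\la k\ra^{-2s+\nu+C}X^2 .
\end{equation}
\end{proposition}

\begin{proof}
The construction is linear in $F$, so we assume that $F$ is real.

\medskip
\textbf{Step 1: The principal part.} Write
\[
F=af_0+f_1,\qquad f_0(\xi)=\frac{F(\xi)+F(-\xi)}{a(\xi)+a(-\xi)} .
\]
Then $f_0$ is even and of order $2s-m$, and $f_1$ is odd and of order $2s$. Define
\begin{equation}\label{e0}
e=\chi(D)\Big[F(D)u\cdot\bu+\Re\big(N_H(u)\,\overline{f_0(D)u}\big)\Big],
\end{equation}
and let $p$ be the quadratic flux in (i). Then $\cS^0=\partial_te+\partial_xp$ is a sum of densities of degree at least four. We claim that it has order $2\sigma=2s+m-1$.

Each term in $e$ or $\cS^0$ is $\chi(D)$ applied to a product of two multilinear expressions, with $F$ or $f_0$ acting on one of them. If the two highest frequencies enter the same factor, then the weight is evaluated at a frequency $O(\xi_{(3)})$. In that case the symbol is $\prec\xi_{(1)}^C\xi_{(3)}^{2s}$, which has order $2s-1$. If they enter different factors, then the orders add. It follows that $e$ has order $2s$, that the terms of $\cS^0$ containing $R$ have order $2\sigma$, and that the other terms have order $2\sigma+1$.

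It remains to gain one order when $R=0$. Write the symmetrized symbol of $\cS^0$ as $\chi(\Sigma)q$. Where $\xi_{(3)}\approx\xi_{(1)}$ there is nothing to prove. Where $\xi_{(3)}\ll\xi_{(1)}$, the regularity of $a$, $N_H$ and $F$ shows that differentiating $q$ in one of the two largest variables lowers its order by one. So it suffices to bound $q$ on $\Sigma=0$, where it is the symbol of $\frac d{dt}\int e\,dx$.

Let $V(u)=a(D)u+N_H(u)$, so that $u_t=-iV(u)$ and
\[
\int e\,dx=\la f_1(D)u,u\ra+\la V(u),f_0(D)u\ra .
\]
Let $c_H$ be the symmetrized symbol of a homogeneous part of $H$, on $\Sigma=0$. Up to a constant and a conjugation, it is the symbol of $N_H$ with any chosen variable as the output. Choosing the largest one, we get $c_H\prec\xi_{(1)}^m\xi_{(3)}^C$.

For the odd part we have $\frac d{dt}\la f_1(D)u,u\ra=dH(u)[if_1(D)u]$. This has symbol
\[
i\,c_H\sum_bf_1\big((-1)^{b+1}\xi_b\big).
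\]
The two largest arguments of $f_1$ are opposite up to $O(\xi_{(3)})$. Hence the sum is $\prec\xi_{(1)}^{2s-1}\xi_{(3)}$, and we obtain order $2\sigma$.

For the even part, the differential $V'(u)$ is symmetric and $\la u_t,f_0(D)V(u)\ra=0$. Therefore
\[
\frac d{dt}\la V(u),f_0(D)u\ra=\la u_t,\mathcal C\ra,\qquad\mathcal C=N_H'(u)f_0(D)u-f_0(D)N_H(u).
\]
The symbol of $\mathcal C$ is that of $N_H$ multiplied by $\sum_bf_0(\xi_b)-f_0(\eta)$, where $\eta$ is the output frequency. There are three cases.
\begin{itemize}
\item Exactly one of the two highest frequencies is an input of $\mathcal C$. It equals $\pm\eta+O(\xi_{(3)})$. Since $f_0$ is even, the last factor is $\prec\xi_{(1)}^{2s-m-1}\xi_{(3)}$. The total order is $(2s-m-1)+2m=2\sigma$.
\item Both are inputs of $\mathcal C$. The bound for $c_H$ gives order $(2s-m)+m\le2\sigma$.
\item Neither is. Then the symbol is $\prec\xi_{(1)}^C\xi_{(3)}^{2s+C}$, which has order $2s$.
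\end{itemize}
This proves the claim.

\medskip
\textbf{Step 2: The balanced quartic terms.} Now let $q$ be the symmetrized symbol of the balanced quartic part of $\cS^0$, for general $R$. The second term in \eqref{e0} contributes a multiple of $\Omega$ to $q$. Hence, near the diagonal and on $\Sigma=A=0$, we have
\begin{equation}\label{branch}
q(\xi,\xi,\eta,\eta)=F(\eta)\Im c_3(\xi,\xi,\eta)+F(\xi)\Im c_3(\eta,\eta,\xi).
\end{equation}
In particular $q^\Delta=0$. On $\Sigma=0$ use the coordinates $A$, $B$ and the mean of the four frequencies. Exchanging both $\xi_1,\xi_3$ and $\xi_2,\xi_4$ shows that $q$ is even in $(A,B)$. Taylor's formula gives
\[
q=A^2q_1+ABq_2+B^2q_3\qquad\text{on }\Sigma=0 .
\]
Expanding \eqref{branch} in $B=\xi-\eta$, we find
\[
q_3^\Delta=\alpha F-\tfrac12F'\Im(\partial_2c_3)^\Delta .
\]
The exchange of $\xi_1$ and $\xi_3$ turns $A^2$ into $B^2$, so $q_1^\Delta=q_3^\Delta$. It also allows us to regard the first term as a multiple of $B^2$. By \eqref{factor}, the middle term is a multiple of $\Omega$. After extending off $\Sigma=0$ and inserting a wider cutoff, we obtain, up to symmetrization,
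\[
q=-i\Omega b+i\Sigma r+n_F\,(\xi_1-\xi_4)(\xi_2-\xi_3).
\]
The symbols $b,r,n_F$ are balanced and $\prec\xi_{(1)}^{2s+C}$, and \eqref{nF} holds. Being balanced, $b$ and $r$ have order $2s$. Denoting the corresponding densities by the same letters, we set $e_F=e-b$ and $p_F=p-r$.

\medskip
\textbf{Step 3: The other terms.} The nonlinear part of $\partial_tb$ has degree at least six. Its symbol is $\prec\xi_{(1)}^C\xi_{(3)}^{2s+C}$, so it has order $2\sigma$. Thus all of $\cS_F$ has order $2\sigma$. Lemma~\ref{l:tr} puts its transversal part in $\cE$, and Lemma~\ref{l:bal}(b) does the same for the balanced terms of degree at least eight.

By Lemma~\ref{l:bal}(b), we only need the diagonal value of the sextic part. The quadratic density contributes $2F\Im c_5^\Delta$. A quartic density contributes its diagonal value times $-i\gamma+i\gamma-i\gamma+i\gamma=0$. A sextic density contributes a multiple of $\Omega$, which vanishes on the diagonal. This proves (iii).

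\medskip
\textbf{Step 4: Proof of (ii).} Near the diagonal, the quartic part of $\cS_F$ has symbol
\[
-iF(\xi_1-\xi_2+\xi_3)\,c_3(\xi_1,\xi_2,\xi_3)+iF(\xi_1)\,\overline{c_3(\xi_2,\xi_3,\xi_4)}-i\Omega e_F^{(4)}+i\Sigma p_F^{(4)} .
\]
Evaluate this on the curve $\xi_1=\xi_3=\xi+\tau/4$, $\xi_2=\xi_4=\xi-\tau/4$, which is unaffected by symmetrization. The result is $O(\tau^2)$, since it agrees with the symbol of $Q_4[n_F]$. On this curve
\[
\Sigma=\tau,\qquad\Omega=a'(\xi)\tau+O(\tau^2),\qquad F(\xi_1-\xi_2+\xi_3)-F(\xi_1)=\tfrac12F'(\xi)\tau+O(\tau^2).
\]
The coefficient of $\tau$ yields (ii), where $\beta$ collects the derivatives of $c_3$.

\medskip
\textbf{Step 5: Localized weights.} If $F\prec1$ is supported near $k$, we omit the second term in \eqref{e0}. The symbols in $\cS^0$ are then $\prec\xi_{(1)}^C$ and supported in $\xi_{(1)}\gtrsim\la k\ra$. So $\la k\ra^{2s-C}\cS^0$ has order $2\sigma$ without any cancellation. The balanced terms are balanced at $k$. Steps 2--4 apply as before, and Lemmas~\ref{l:tr} and~\ref{l:bal} give \eqref{loc-source}.
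\end{proof}

\section{Interaction Morawetz identities}\label{s:mor}

\subsection{The general identity}
Suppose that $\partial_te+\partial_xp=\cS$ and $\partial_t\tilde e+\partial_x\tilde p=\tilde\cS$. With $\sfe=\int_{-\infty}^x\tilde e$, we have
\begin{equation}\label{IM}
p\tilde e-e\tilde p=\partial_t(e\,\sfe)+\partial_x(p\,\sfe)-\cS\,\sfe-e\int_{-\infty}^x\tilde\cS .
\end{equation}
We apply this to superpositions of the laws in Proposition~\ref{p:df}. On $\Sigma=0$ take $(\xi_1,\xi_3,A)$ as coordinates. Consider a symbol
\begin{equation}\label{w}
w(\xi_1,\xi_3,A)=\int F_z(\xi_1)\,G_z(\xi_3)\,e^{iy_zA}\,dz
\end{equation}
with bounded support in $A$, and choose $\chi=1$ on that support. Let
\[
J=\int\big(p_{F_z}e_{G_z}^{y_z}-e_{F_z}p_{G_z}^{y_z}\big)\,dz .
\]
By Proposition~\ref{p:df}(i), the quartic part of $J$ has symbol
\begin{equation}\label{J4}
w\,(a'_{12}-a'_{34})=wBg\qquad\text{on }\Sigma=0 .
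\end{equation}
The sextic part is the sum of two densities, which come from the quartic corrections for $F_z$ and for $G_z$ respectively. By Proposition~\ref{p:df}(ii), their diagonal values are
\begin{equation}\label{J6}
\big(\tfrac12\gamma\,\partial_{\xi_1}w+\beta w\big)(\xi,\xi,0)\qquad\text{and}\qquad-\big(\tfrac12\gamma\,\partial_{\xi_3}w+\beta w\big)(\xi,\xi,0).
\end{equation}
In the applications, \eqref{w} comes from Fourier inversion in compactly supported variables. The coefficients then decay as fast as we need in $z$, and we suppress the integration in $z$.

\subsection{The balanced case}
Set $U_k^2=\sum_{l=k+O(1)}\varrho*|u_l|^2$, where the range of $l$ covers the supports of the densities balanced at $k$ which occur below. Such a density, of degree $d$ and with symbol $\prec1$, is pointwise $O((\delta\la k\ra^{-s})^{d-2}U_k^2)$.

\begin{proposition}\label{p:virial}
Let $n\prec1$ be balanced at $k$.

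a) We have
\begin{equation}\label{virial}
Q_4[n]+Q_6[n^\Delta\gamma/a'']=\partial_t\sfb+\partial_x\sfr+\cE,
\end{equation}
where
\[
|\sfb|+|\sfr|\lesssim\delta^2\la k\ra^{-2s+C}U_k^2,\qquad\|\cE\|_{L^1}\lesssim\delta\la k\ra^{-3s+\nu+C}X^2 .
\]

b) Uniformly in $y$,
\[
\Big|\iint Q_4[n](u,\bu,u^y,\bu^y)\,dxdt\Big|\lesssim\la k\ra^{-2s+C}(\bD+\delta^4+\delta X^2).
\]
\end{proposition}

\begin{proof}
Take $w=Bn/g$, so that $w\prec\la k\ra^C$. Fourier inversion in all three variables gives \eqref{w}, with $F_z$ and $G_z$ supported near $k$. We use the localized version of Proposition~\ref{p:df}. Then $J$ is balanced at $k$, and
\[
\|e\|_{L^\infty_tL^1_x}+\|\sfe\|_{L^\infty}\lesssim\delta^2\la k\ra^{-2s+C}.
\]
In \eqref{IM}, the products $e\,\sfe$ and $p\,\sfe$ satisfy the bound required of $\sfb$ and $\sfr$. By \eqref{loc-source}, the last two terms are $O(\delta^2\la k\ra^{-4s+\nu+C}X^2)$ in $L^1$.

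By \eqref{J4}, the quartic part of $J$ has symbol $nB^2$ on $\Sigma=0$. It therefore differs from $Q_4[n]$ by the $x$ derivative of a quartic density balanced at $k$, which we include in $\sfr$. Since $B=\xi_1-\xi_3-A$, the sum of the two expressions in \eqref{J6} is $n^\Delta\gamma/a''$. By Lemma~\ref{l:bal}(b), we may replace the sextic part of $J$ by $Q_6[n^\Delta\gamma/a'']$ and discard the terms of degree eight. This proves (a).

For (b), translate the $G_z$ densities by $y$ and integrate \eqref{IM}. The boundary terms, the source terms and the terms of degree eight are estimated as before. The sextic terms are bounded by H\"older's inequality and \eqref{D}.
\end{proof}

This removes the quartic terms from the conservation laws.

\begin{corollary}\label{c:source}
For every weight $F$,
\begin{equation}\label{source}
\cS_F=Q_6[\kappa F+\vartheta F']+\sum_k(\partial_t\sfb_k+\partial_x\sfr_k)+\cE,\qquad\|\cE\|_{L^1}\lesssim X_{tr}^2+\delta X^2,
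\end{equation}
where
\[
|\sfb_k|+|\sfr_k|\lesssim\delta^2\la k\ra^CU_k^2,\qquad\|\partial_t\sfb_k+\partial_x\sfr_k\|_{L^1}\lesssim\la k\ra^{\nu+C}X^2 .
\]
Moreover, $\|Q_6[\kappa F+\vartheta F']\|_{L^1}\lesssim X^2$.
\end{corollary}

\begin{proof}
Apply \eqref{virial} to each symbol $\phi_k(\xi_1)n_F\prec\la k\ra^{2s+C}$, and sum over $k$. By \eqref{kappa} and \eqref{nF},
\[
2F\Im c_5^\Delta-n_F^\Delta\gamma/a''=\kappa F+\vartheta F' .
\]
The $L^1$ bound for $\partial_t\sfb_k+\partial_x\sfr_k$ follows from \eqref{virial} and Lemma~\ref{l:bal}(a). The last assertion is Lemma~\ref{l:pos}(b), since $|\kappa F+\vartheta F'|\lesssim h_0$.
\end{proof}

\subsection{The transversal case}

\begin{proposition}\label{p:tr}
We have $X_{tr}^2\lesssim\delta^4+\delta X^2$.
\end{proposition}

\begin{proof}
Fix $j$ and $y$. Let $\theta(\xi)=\la\xi\ra^\sigma(1-\psi(\xi-j))$, where $\psi$ is a smooth cutoff which equals $1$ on $[-5,5]$ and is supported in $[-8,8]$. By \eqref{square}, it suffices to show that, uniformly in $y$,
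\begin{equation}\label{goal}
\|\theta(D)u\cdot\bu_j^y\|_{L^2}^2\lesssim\la j\ra^{-2\nu}(\delta^4+\delta X^2).
\end{equation}
We take
\[
w=\frac{\theta(\xi_1)\theta(\xi_2)\phi_j(\xi_3)\phi_j(\xi_4)}{a'_{12}-a'_{34}} .
\]
On its support $|A|\le2$ and $|B|\geq4$. By \eqref{transv} and the monotonicity of $a'$, the denominator has modulus $\gtrsim\la\xi_1\ra^{m-1}\la j\ra^{-C}$. Hence
\[
w\prec\la j\ra^C\la\xi_1\ra^{2s},\qquad\partial_{\xi_1}w\prec\la j\ra^C\la\xi_1\ra^{2s-1}.
\]
Fourier inversion in $(\xi_3,A)$ gives \eqref{w}, where $\la j\ra^{-C}F_z$ is a weight and $G_z$ is supported near $j$. We use the general version of Proposition~\ref{p:df} for $F_z$, and the localized version for $G_z$. Translate the $G_z$ densities by $y$ and integrate \eqref{IM}. By \eqref{J4}, the quartic part of $J$ gives the left side of \eqref{goal}. We estimate the other contributions in turn.

\medskip
\textbf{I. The boundary terms and the source $\tilde\cS$.} We have
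\[
\|e\|_{L^\infty_tL^1_x}\lesssim\delta^2\la j\ra^C,\qquad\|\sfe\|_{L^\infty}\lesssim\delta^2\la j\ra^{-2s+C}.
\]
By \eqref{loc-source}, these terms are $O(\la j\ra^{-2s+\nu+C}(\delta^4+\delta^2X^2))$.

\medskip
\textbf{II. The terms of $J$ of degree at least six.} Each is the product of a density of order $2\sigma$ and a density balanced at $j$. Its symbol satisfies
\[
q\prec\la j\ra^{-\frac s2+C}\,\xi_{(1)}^{2\sigma}\,\xi_{(3)}^{s/2}.
\]
To check this, let $\lambda$ be the highest frequency in the first factor. If $\lambda\geq\la j\ra$, then $\xi_{(3)}\gtrsim\la j\ra$. If $\lambda<\la j\ra$, then $\xi_{(1)}\approx\la j\ra$, $\xi_{(3)}\gtrsim\lambda$ and $q\prec\lambda^{2\sigma+C}\la j\ra^C$. Both cases give the stated bound.

By Lemma~\ref{l:tr}, the transversal part contributes $O(\delta^2\la j\ra^{-s/2+C}X^2)$. The balanced part is balanced at $j$, with symbol $\prec\la j\ra^{2s+C}$. Since $w$ vanishes near the diagonal, both expressions in \eqref{J6} are zero. By Lemma~\ref{l:bal}(b), this part contributes $O(\delta\la j\ra^{-s+\nu+C}X^2)$.

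\medskip
\textbf{III. The source $\cS$.} We must bound $\iint\cS\,\sfe$, and we use \eqref{source}. Fix a large constant $K$. The sextic term, the error $\cE$, and the terms with $|k-j|\le K$ have total $L^1$ norm $O(\la j\ra^{\nu+C}X^2)$. They contribute $O(\delta^2\la j\ra^{-2s+\nu+C}X^2)$.

For $|k-j|>K$ we integrate by parts:
\[
\iint(\partial_t\sfb_k+\partial_x\sfr_k)\,\sfe=\int\sfb_k\,\sfe\,dx\,\Big|_{\partial I}-\iint\sfb_k\int_{-\infty}^x\tilde\cS-\iint(\sfr_k\tilde e-\sfb_k\tilde p).
\]
After summation in $k$, the first two terms are bounded as in I. If $K$ is large enough, every index in $U_k$ is at distance at least $10$ from every index in $U_j$. So the last terms sum to at most
\[
\delta^2\la j\ra^C\sum_{|k-j|>K}\la k\ra^C\iint U_k^2\,(U_j^y)^2\lesssim\delta^2\la j\ra^CX_{tr}^2\sum_k\frac{\la k\ra^C}{(\la k\ra+\la j\ra)^{2\sigma}}\lesssim\delta^2\la j\ra^{-s}X^2 .
\]

Since $s\geq10\nu$ and $\nu\gg C$, all these bounds are acceptable in \eqref{goal}.
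\end{proof}

\section{The balance law and the a priori bounds}\label{s:bal}

\begin{proposition}\label{p:balance}
We have
\begin{equation}\label{XD}
X^2\lesssim\delta^4+\bD .
\end{equation}
For every weight $F$, with $I=[t_0,t_1]$,
\begin{equation}\label{balance}
\int F(\xi)|\hat u(t,\xi)|^2d\xi\ \Big|_{t_0}^{t_1}=\cL(\kappa F+\vartheta F')+O(\delta^4+\delta\bD).
\end{equation}
For every real $\theta\prec\la\xi\ra^{s/2+C}$,
\begin{equation}\label{sign}
\Re\cL(\gamma\theta^4)\lesssim\delta^4+\delta\bD .
\end{equation}
\end{proposition}

\begin{proof}
The expression $|\partial_x(u_k\bu_j^y)|^2$ has the form $Q_4[n](u,\bu,u^y,\bu^y)$. So Proposition~\ref{p:virial}(b) and \eqref{D} give $X_{bal}^2\lesssim\bD+\delta^4+\delta X^2$. Together with Proposition~\ref{p:tr} and the finiteness of $X$, this proves \eqref{XD}. It also shows that
\[
X_{tr}^2+\delta X^2\lesssim\delta^4+\delta\bD .
\]

To obtain \eqref{balance}, integrate \eqref{source}. At a fixed time, the nonquadratic part of $e_F$ and the sum of the $\sfb_k$ are both $O(\delta^4)$ in $L^1_x$.

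For \eqref{sign}, choose real symbols $\theta_k\prec\la k\ra^{s/2+C}$, supported near $k$, with $\sum\theta_k^4=a''\theta^4$. The nonnegative function $\big|\partial_x|\theta_k(D)u|^2\big|^2$ has the form $Q_4[n]$ with $n^\Delta=\theta_k^4$. Integrate \eqref{virial} for this $n$ and sum over $k$.
\end{proof}

\begin{corollary}\label{c:apriori}
Let $I=[0,T]$. The following bounds hold for $t\in I$.
\begin{enumerate}[label=(\alph*)]
\item For any conservative flow,
\[
\big|\|u(t)\|_{H^s}^2-\|u(0)\|_{H^s}^2\big|\lesssim\delta^4+t\delta^{10}.
\]
\item For a defocusing flow,
\[
X^2\lesssim\delta^4,\qquad\|u(t)\|_{H^s}^2\le\|u(0)\|_{H^s}^2+O(\delta^4).
\]
\item Under the assumptions of Theorem~\ref{t:foc},
\[
X^2\lesssim\delta^2,\qquad\|u(t)\|_{H^s}^2\le\|u(0)\|_{H^s}^2+O(\delta^4).
\]
\end{enumerate}
\end{corollary}

\begin{proof}
We may take $t=T$. Let $F=\la\xi\ra^{2s}$. By Corollary~\ref{c:source} and \eqref{XD}, the right side of \eqref{balance} is $O(\delta^4+\bD)$.

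\medskip
(a) We use the Gagliardo--Nirenberg inequality
\[
\|f\|_{L^3_x}^3\lesssim\|f\|_{L^1_x}^{5/3}\|\partial_xf\|_{L^2_x}^{4/3}
\]
for $f=|u_k|^2$, followed by H\"older's inequality in time. This gives
\[
\|u_k\|_{L^6}^6\lesssim T^{\frac13}\delta^{\frac{10}3}X^{\frac43}\la k\ra^{-3s}.
\]
By \eqref{D} and \eqref{XD}, we get $\bD\lesssim(T\delta^{10})^{1/3}(\delta^4+\bD)^{2/3}$. Hence $\bD\lesssim\delta^4+T\delta^{10}$.

\medskip
(b) Take $\theta=(h_0/\gamma)^{1/4}$ in \eqref{sign}. By Lemma~\ref{l:pos}(a), $\bD\lesssim\delta^4+\delta\bD$. Hence $\bD\lesssim\delta^4$.

\medskip
(c) Let $\omega=c\la\xi\ra^{-C_0}\le\max\{\gamma,-\kappa\}$. Choose a smooth real function $\psi$ which vanishes on $(-\infty,\frac12]$ and equals $1$ on $[1,\infty)$, and set
\[
\theta=\psi(\gamma/\omega)\,(2h_0/\omega)^{\frac14}.
\]
Then $\gamma\theta^4\geq0$ everywhere. Where $\gamma\geq\omega$, we have $\gamma\theta^4-\kappa F\geq2h_0-|\kappa|F\geq h_0$. Elsewhere $-\kappa\geq\omega$, and since $\vartheta=0$ this gives $-\kappa F\gtrsim h_0$. So $\gamma\theta^4-\kappa F-c_1h_0$ is admissible for a small $c_1>0$. By Lemma~\ref{l:pos}(a) and \eqref{sign},
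\[
\Re\cL(\kappa F)\le-c_1\bD+O(\delta^4+\delta\bD).
\]
Now \eqref{balance} yields
\[
\|u(T)\|_{H^s}^2+\tfrac12c_1\bD\le\|u(0)\|_{H^s}^2+O(\delta^4),
\]
and (c) follows.
\end{proof}

\section{Well-posedness and the global results}\label{s:wp}

The map $u\mapsto\bu(-t,-x)$ reverses time, and preserves (H1), (H2) and any real $\gamma$. So we only consider $t\geq0$.

\subsection{Existence}
Let $P_L=\chi(D/L)$, with $0\le\chi\le1$. Replace $N(u)$ by $P_LN(P_Lu)$ and $u_0$ by $P_Lu_0$. The new equation is conservative and satisfies (H2) uniformly in $L$. It is an ordinary differential equation in a space of band limited functions, so $X<\infty$ for its solution $u^{(L)}$.

By Corollary~\ref{c:apriori}(a) and a continuity argument, $u^{(L)}$ exists on $[0,c\epsilon^{-8}]$ and $\|u^{(L)}\|_{L^\infty H^s}\le2\epsilon$. The proof of that corollary also bounds $X$ uniformly in $L$. The time derivatives are bounded in $L^\infty H^{s-m}$. So a subsequence converges weakly, and in $C_tH^{s-1}_{loc}$, to a limit $u$.

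The kernels of the frequency localized pieces of $N$ are integrable, and the sum over the pieces converges uniformly. Hence $u$ solves \eqref{eq}. By lower semicontinuity, $\|u\|_{L^\infty H^s}\le2\epsilon$ and $X_{tr}<\infty$. Thus Section~\ref{s:bal} applies to $u$ itself, and \eqref{long} follows.

\subsection{Uniqueness}
Solutions in $L^\infty H^s$ are continuous in $H^{s-1}$. It therefore suffices to compare two solutions $u^0,u^1$ which have size $\delta\ll1$ in $H^{s-1}$, on an interval $[0,T]$ with $T\le1$. Here superscripts are labels. The difference $v=u^1-u^0$ solves
\[
iv_t=\mathcal Hv+\mathcal Rv,\qquad\mathcal H=a(D)+\int_0^1N_H'(u^0+\tau v)\,d\tau,\qquad\mathcal R=\int_0^1R'(u^0+\tau v)\,d\tau .
\]
Set
\[
W=\varrho*\big(|\la D\ra^\nu u^0|^2+|\la D\ra^\nu u^1|^2\big),\qquad Z=\int W\,|\la D\ra^{m-\frac12}v|^2dx .
\]
We have $W(x+y)\lesssim\la y\ra^4W(x)$. Hence multipliers with symbol $\prec1$ are bounded on $L^2(Wdx)$, and unit frequency pieces are almost orthogonal in that space.

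Consider a density which is quadratic in $v$ and at least quadratic in $u^0,u^1$. Suppose that its symbol has order $2m-1$ in the frequencies of $v$, and grows like a power $C$ of the other frequencies. By \eqref{square} and Cauchy--Schwarz, its $L^1_x$ norm is $O(Z)$.

The operator $\mathcal H$ is symmetric, and $E=\la\mathcal Hv,v\ra\approx\|v\|_{H^{m/2}}^2$. Since $m\le2m-1$,
\begin{equation}\label{diff-E}
\Big|\frac{dE}{dt}\Big|=\big|\la(\partial_t\mathcal H)v,v\ra+2\la\mathcal Hv,-i\mathcal Rv\ra\big|\lesssim Z .
\end{equation}

To bound $Z$ we use the odd weight $f_1=\xi\la\xi\ra^{m-1}$. Take now an even $\chi\in C_c^\infty$ with $\chi(0)=1$ and nonnegative Fourier transform, so that $\chi(D)W\approx W$. Let $e=\chi(D)(f_1(D)v\cdot\bar v)$, and let $p$ be its quadratic flux. We claim that
\[
\|\partial_te+\partial_xp\|_{L^1_x}\lesssim Z .
\]
The terms containing $\mathcal R$ have order $2m-1$. Those containing $N_H'$ have order $2m$, and as in Section~\ref{s:df} it suffices to gain one order in their integral. That integral is an average of the expressions $\la[N_H',if_1(D)]v,v\ra$. The operator $if_1(D)$ commutes with complex conjugation, so the commutator has order $2m-1$. The claim follows.

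Let $\rho=(1+f_1a')^{1/2}\approx\la\xi\ra^{m-1/2}$. Then $p$ differs from $\chi(D)|\rho(D)v|^2$ by a quadratic density of order $2m-2$. Estimating this error by interpolation, we get
\[
\Re\int Wp\,dx\geq cZ-O(\delta^2E).
\]
The function $\mathsf q=\int_{-\infty}^xW$ and its time derivative are uniformly $O(\delta^2)$. Hence
\[
\frac d{dt}\Re\int\mathsf q\,e\,dx\geq cZ-O(\delta^2E+\delta^2Z),\qquad\Big|\int\mathsf q\,e\,dx\Big|\lesssim\delta^2E .
\]
It follows that $\int_0^TZ\,dt\lesssim\delta^2\sup E$. By \eqref{diff-E}, $\sup E\lesssim E(0)$. This proves uniqueness, and completes the proof of Theorem~\ref{t:long}.

\subsection{Proof of Theorems~\ref{t:global} and \ref{t:foc}}
Suppose that the solution exists on $[0,T]$, with $\|u\|_{L^\infty H^s}\le2\epsilon$ and $X_{tr}<\infty$. The existence result extends it to $[0,T+1]$, with $\|u\|_{L^\infty H^s}\le4\epsilon$ and $X_{tr}<\infty$. Corollary~\ref{c:apriori}(b), respectively (c), improves the bound back to $2\epsilon$. By induction the solution is global. On every interval $[0,T]$ we have $X\lesssim\epsilon^2$ in Theorem~\ref{t:global}, and $X\lesssim\epsilon$ in Theorem~\ref{t:foc}.

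Summing over unit frequency pieces gives
\[
\|\la D\ra^{\frac s4}u\|_{L^6}^3+\sup_y\|\partial_x(u\bu^y)\|_{L^2}\lesssim X .
\]
Finally, $t\mapsto\|u(t)\|_{L^6_x}^6$ is integrable and Lipschitz, so it tends to zero. Interpolation with the $H^s$ bound gives the decay in $L^\infty$. \qed

\section{Sharpness of the time scale}\label{s:sharp}

Here we prove Theorem~\ref{t:sharp}. The solution to \eqref{model} is smooth and even, and it continues as long as its $H^1$ norm stays bounded. Define $\eta(t)$ and the energy excess $\mathcal D$ by
\[
\int|u|^2dx=2\eta,\qquad\mathcal D(u)=\frac12\int\big(|u_x|^2-|u|^4\big)\,dx+\frac{\eta^3}3 .
\]
Thus $\eta_0=\eta(0)=\epsilon^2$. Let
\[
\nabla\mathcal D=-\tfrac12u_{xx}-|u|^2u+\tfrac12\eta^2u .
\]
Then $u_t=-i\nabla\mathcal D+\frac i2\eta^2u+|u|^4u$, and
\begin{equation}\label{ode}
\dot\eta=\int|u|^6dx,\qquad\dot{\mathcal D}=2\la\nabla\mathcal D,|u|^4u\ra .
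\end{equation}

Let $S=\operatorname{sech}x$ and $\Lambda=1+x\partial_x$, and set
\[
L_+=-\tfrac12\partial_x^2+\tfrac12-3S^2,\qquad L_-=-\tfrac12\partial_x^2+\tfrac12-S^2 .
\]
We have $L_+\Lambda S=-S$ and $\la S,\Lambda S\ra=1$. By Weinstein's theorem \cite{W}, $L_-$ is nonnegative with kernel spanned by $S$, and $L_+$ is coercive in $H^1$ on even functions orthogonal to $S$.

As long as $u$ stays close to the family of solitons, we can write
\[
u=e^{i\theta(t)}\,\eta\,U(t,\eta x),\qquad U=S+v,\qquad v=v_1+iv_2,\qquad\la v_2,\Lambda S\ra=0 .
\]
Initially $v=0$. Denote $\|v\|=\|v\|_{H^1}$. Since $\|U\|_{L^2}=\|S\|_{L^2}$, we have $\la v_1,S\ra=O(\|v\|^2)$. Hence, for small $v$,
\[
d:=\eta^{-3}\mathcal D(u)=\mathcal D(U)\approx\|v\|^2 .
\]

Introduce the time $\tau$ by $d\tau=\eta^2dt$, and set $\mu=\theta_\tau-\frac12$. Then
\[
U_\tau=-i\nabla\mathcal D(U)-i\mu U+\eta^2\big(|U|^4U-\|U\|_{L^6}^6\Lambda U\big),\qquad\eta_\tau=\eta^3\|U\|_{L^6}^6 .
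\]
Here $\nabla\mathcal D(U)=L_+v_1+iL_-v_2+O(\|v\|^2)$ in $L^2$. For a real Schwartz function $\varphi$, the imaginary part of the equation gives
\[
\frac d{d\tau}\la v_2,\varphi\ra=-\la L_+v_1,\varphi\ra-\mu\la S+v_1,\varphi\ra+O(\|v\|^2+\eta^2\|v\|).
\]
Taking $\varphi=\Lambda S$, we find $\mu=O(\|v\|^2+\eta^2\|v\|)$. Taking next $\varphi=S^5$, we obtain
\[
\frac d{d\tau}\la v_2,S^5\ra=-\la L_+v_1,S^5\ra+O(\|v\|^2+\eta^4).
\]
On the other hand, \eqref{ode} gives
\[
d_\tau=2\eta^2\la L_+v_1,S^5\ra+O(\eta^2\|v\|^2).
\]
The linear terms cancel in the corrected quantity
\[
Y=d+2\eta^2\la v_2,S^5\ra+K\eta^4 .
\]
For a large constant $K$ we have $Y\approx\|v\|^2+\eta^4$, and
\[
Y_\tau\lesssim\eta^2Y\approx(\log\eta)_\tau\,Y .
\]
Therefore $Y\lesssim\eta_0^4(\eta/\eta_0)^{K_1}$, for an absolute constant $K_1\geq2$.

Take $c=1/K_1$. Then $Y\lesssim\eta_0^3$ as long as $\eta\le\eta_0^{1-c}$. By continuity, the decomposition of $u$ persists throughout this range. There $\dot\eta\approx\eta^5$, so $\eta$ reaches the value $\eta_0^{1-c}$ at a time $t\approx\eta_0^{-4}=\epsilon^{-8}$. At that time $\|u(t)\|_{L^2}=\sqrt2\,\epsilon^{1-c}$. \qed

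\end{document}
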